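\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,textcomp}

\newcommand{\dz}{\mathbb Z}
\newcommand{\dc}{\mathbb C}
\newcommand{\p}{\mathbb P}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\pic}{\mathrm{Pic}}
\newcommand{\pgl}{\mathrm{PGL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\aq}{\mathfrak A_4}
\newcommand{\sq}{\mathfrak S_4}
\newcommand{\ac}{\mathfrak A_5}
\newcommand{\st}{\mathfrak S_3}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exam}[equation]{Example}

\title[A fixed point theorem for linearisable threefolds]{Quantum cohomology and a fixed point theorem for linearisable Fano threefolds}
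\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a non-trivial finite group with trivial centre which is not dihedral. We construct an integer-valued $G$-birational invariant of smooth projective threefolds that ties the number of $G$-fixed points to quantum cohomology. We deduce that any non-dihedral finite group acting linearisably on a smooth Fano threefold with invariant Picard rank one fixes a point, or acts non-faithfully on an invariant smooth rational curve, unless the threefold has the Betti numbers of $\p^3$. This solves the linearisation problem for the $G$-Fano threefold $(\p^1)^3$ and, for groups without cyclic normal subgroups, for all smooth $G$-Fano threefolds of higher Picard rank. The invariant also shows that an irreducible and a reducible linear action on $\p^3$ are never conjugate in the Cremona group.
\end{abstract}
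\maketitle

\section{Introduction}

All varieties are complex. Let a finite group $G$ act faithfully on a smooth projective threefold $X$. The action is \emph{linearisable} if there is a $G$-birational map $X\dashrightarrow\p(V)$, where $V$ is a linear representation of $G$ of dimension four. The basic case is that of \emph{$G$-Fano threefolds}, by which we mean smooth Fano threefolds with $\pic^G(X)\cong\dz$.

There are six families of rational $G$-Fano threefolds of Picard rank greater than one, namely \textnumero 2.12, 2.21, 2.32, 3.13, 3.27 and 4.1. For the middle four, Kuznetsov and Prokhorov \cite{KP} proved that a form of Picard rank one over a field of characteristic zero is rational if and only if it has a rational point. The necessity of a point is the easy half of their theorem, but its equivariant version is available only for abelian groups \cite{RY}: a fixed point with irreducible tangent representation disappears after one blow-up. Malbon and Pinardin \cite{MP} settled the linearisation problem for the family \textnumero 2.21, where abelian subgroups turn out to give the only obstruction. We show that in general there is a further obstruction, and that the fixed points of a non-abelian group are governed by a birational invariant after all.

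Call $G$ \emph{admissible} if it is non-trivial, has trivial centre, and is not dihedral. A \emph{special curve} is a $G$-invariant smooth irreducible rational curve in $X$ on which $G$ does not act faithfully. If $G$ is admissible, the set $X^G$ and the number $s(X)$ of special curves are finite (Lemma~\ref{lemm:local}).

\begin{theo}\label{theo:inv}
Let $G$ be admissible. One can attach to every smooth projective threefold $X$ with a faithful $G$-action an integer $\iota(X)$ with the following properties.
\begin{enumerate}
\item The number $\iota(X)$ is a $G$-birational invariant.
\item If $X=\p(V)$, then the irreducible summands of $V$ have dimensions $(4)$, $(3,1)$ or $(2,2)$, and $\iota(X)$ equals $4$, $6$ or $8$, respectively.
\item If $X$ is rational, then
$$\iota(X)\le 2+2\rk\pic^G(X)+2|X^G|+2s(X).$$
The inequality is strict unless $G$ acts trivially on $\pic(X)$ and $b_3(X)=0$.
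\end{enumerate}
\end{theo}

\begin{coro}\label{coro:linear}
Let $V$ and $V'$ be four-dimensional representations of a finite group $G$ that acts faithfully on $\p(V)$ and $\p(V')$. If these are $G$-birational and $V$ is irreducible, then $V'$ is irreducible.
\end{coro}

\noindent For instance, the actions of $\ac$ on $\p(V_4)$ and $\p(V_3\oplus\dc)$, with $V_d$ irreducible of dimension $d$, are not conjugate in the Cremona group of rank three.

The smooth Fano threefolds with $b_2=1$ and $b_3=0$ are $\p^3$, the quadric, the quintic del Pezzo threefold $V_5$, and the threefolds $V_{22}$ \cite{IP}. For all the others we obtain a fixed point theorem, with no assumption on the centre of $G$.

\begin{theo}\label{theo:fixed}
Let $X$ be a $G$-Fano threefold with $b_2(X)+b_3(X)>1$, where $G$ is not dihedral. If the action is linearisable, then $X$ contains a $G$-fixed point or a special curve.
\end{theo}

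\noindent This leads to two linearisation criteria.

\begin{theo}\label{theo:cube}
Let $X=(\p^1)^3$, and let $G\subset\aut(X)$ be a finite subgroup with $\pic^G(X)\cong\dz$. The following are equivalent.
\begin{enumerate}
\item The action of $G$ is linearisable.
\item Either $G$ fixes a point, or $G$ is conjugate to a subgroup of $D_n\times\st$ with $n$ odd, where the dihedral group $D_n\subset\pgl_2(\dc)$ of order $2n$ acts diagonally and $\st$ permutes the factors.
\end{enumerate}
\end{theo}

\begin{theo}\label{theo:higher}
Let $X$ be a $G$-Fano threefold with $\rk\pic(X)>1$, and suppose that $G$ has no non-trivial cyclic normal subgroup. The following are equivalent.
\begin{enumerate}
\item The action of $G$ is linearisable.
\item The group $G$ fixes a point, and either $X$ is in the family \textnumero 2.21 or \textnumero 3.27, or $X$ is in the family \textnumero 3.13 and $G$ acts on $\pic(X)$ through $\dz_3$.
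\end{enumerate}
\end{theo}

\noindent In particular, a fixed point is not sufficient in the family \textnumero 3.13 (Example~\ref{exam:frames}). For groups with a non-trivial cyclic normal subgroup, we do not obtain a complete criterion in the families \textnumero 2.32 and \textnumero 3.13.

The construction belongs to the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blow-up theorem \cite{Ir23}. Cavenaghi, Katzarkov and Kontsevich \cite{CKK} developed its equivariant form. The idea of correcting a count of atoms by fixed loci is theirs; they apply it to groups of prime order and curves of genus at least two. See \cite{KTT} for a version using intermediate Jacobians, and \cite{ESS} for categorical atoms of $G$-surfaces. Here we count atoms of rank one, which are invisible to the intermediate Jacobian. For $\aq$, $\sq$ and $\ac$ they must be counted with signs, which we read from orbifold quantum cohomology. The orbifold blow-up formula is assumed as a conjecture in \cite{CKK}, so we prove the numerical statement that we need. We use the master space and the shift operators of \cite{Ir23}, but replace the Fourier analysis by the computation of a determinant. Complementary results on the birational rigidity of $(\p^1)^3$ are in \cite{CDK,Stor}.

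\section{Simple points of quantum cohomology}

In this section and the next, $G$ is any finite group and $K\subset G$ is an abelian subgroup. A $G$-variety is smooth and projective. It may be disconnected, and the action need not be faithful.

\subsection{The numbers $n_m$}

For a $G$-variety $Y$, let $H(Y)$ be its even cohomology with complex coefficients. The even Chen--Ruan cohomology of the stack $[Y/K]$ is
$$H_K(Y)=\bigoplus_{g\in K}H(Y^g)^K.$$
The summand with $g=1$ is the \emph{untwisted sector}. Fix a sufficiently divisible $G$-invariant ample class $\omega$ and a homogeneous basis $(\phi_i)$ of $H(Y)^G$. Consider the big quantum products $\star$ of $Y$ and of $[Y/K]$, see \cite{AGV}, at the parameter $\tau=\sum t_i\phi_i$, with a curve of class $d$ weighted by $q^{\omega\cdot d}$. They are defined over $\dc[[q,t]]$, and the product on $H_K(Y)$ is $K$-graded.

A $K$-cover of a curve of genus zero that is branched at no more than one marking is trivial. Hence the genus zero invariants of $[Y/K]$ with exactly one twisted insertion vanish, and those with none are the invariants of $Y$ divided by $|K|$. In particular, the two products agree on $H(Y)^K$. Thus, if $L$ is an algebraically closed field containing $\dc[[q,t]]$, the commutative algebra
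$$\mathcal A=(H(Y)^G\otimes L,\star)$$
is a subalgebra of both $H(Y)\otimes L$ and $H_K(Y)\otimes L$. For $\xi\in\Spec\mathcal A$, let $e_\xi\in\mathcal A$ be the corresponding idempotent.

\begin{defi}\label{defi:simple}
The point $\xi$ is \emph{simple} if $e_\xi\star(H(Y)\otimes L)$ has dimension one. Its \emph{multiplicity} is then the dimension of $e_\xi\star(H_K(Y)\otimes L)$. We write $n_m(Y)$ for the number of simple points of multiplicity $m$.
\end{defi}

\noindent These numbers depend only on the dimensions of the joint generalised eigenspaces of the operators $\phi_i\star$, so they are unchanged by any extension of fields.

\begin{lemm}\label{lemm:novikov}
The numbers $n_m(Y)$ do not depend on $\omega$. They do not change if $q^{\omega\cdot d}$ is replaced by $\chi(d)q^{\omega\cdot d}$, where $\chi$ is a character of $(H^2(Y,\mathbb Q)^G)^\vee$ with values in a field extension of $\dc$.
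\end{lemm}

\begin{proof}
Let $\Gamma\subset(H^2(Y,\mathbb Q)^G)^\vee$ be the monoid generated by the classes of stable maps to $[Y/K]$, and let $t'$ denote the variables $t_i$ with $\deg\phi_i\ne2$. By the divisor equation, the matrices of $\phi_i\star$ are obtained from matrices over $\dc[[\Gamma]][[t']]$, independent of $\omega$ and $\chi$, by the substitution
$$Q^d\longmapsto\chi(d)\,q^{\omega\cdot d}e^{\tau\cdot d}.$$
This substitution is injective, because only finitely many $d\in\Gamma$ have a given degree and the series $e^{\tau\cdot d}$ are linearly independent.
\end{proof}

\subsection{First properties}

\begin{lemm}\label{lemm:basic}
Let $Y$ be a $G$-variety.
\begin{enumerate}
\item If $G$ preserves no component of $Y$, or if $Y$ is a connected curve of positive genus, then there are no simple points.
\item We have $\sum_m n_m(Y)\le\dim H(Y)^G$. If equality holds, then $G$ acts trivially on $H(Y)$, the odd cohomology of $Y$ vanishes, and $\sum_m m\,n_m(Y)=\dim H_K(Y)$.
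\item Equality holds for projective spaces and for the quadric threefold.
\item If $K$ is the Klein four subgroup of a subgroup $\aq\subset G$, then every simple point has multiplicity $1$ or $4$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) In the first case, $H(Y)\otimes L$ is the direct sum of the $\mathcal A$-modules given by the components, and components in one orbit give isomorphic modules. In the second, $\star$ is the cup product, so $\mathcal A$ is local of dimension two.

(2) The algebra $\mathcal A$ has at most $\dim H(Y)^G$ points. If equality holds, all of them are simple, so $\dim H(Y)=\dim H(Y)^G$ and the multiplicities add up to $\dim H_K(Y)$. Suppose that $e_\xi$ does not annihilate the odd cohomology. Since the Poincar\'e pairing is non-degenerate, there are odd classes $u,v$ with $u\star v=e_\xi$. Then $e_\xi=(u\star v)^2=0$, which is absurd.

(3) The group acts trivially on cohomology. At $t=0$, the hyperplane class generates the algebra, with the relation $h^{n+1}=Q$ for $\p^n$ and $h^4=4Qh$ for the quadric, where $Q$ is a power of $q$. These polynomials have distinct roots, so $\mathcal A$ is reduced.

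(4) The algebra $e_\xi\star(H_K(Y)\otimes L)$ is $K$-graded, and its untwisted part is $Le_\xi$. The pairing is non-degenerate, so every non-zero homogeneous element is invertible. Hence each graded piece has dimension at most one. An element of order three in $\aq$ fixes $e_\xi$ and permutes the three twisted pieces transitively.
\end{proof}

\section{The blow-up formula}

This section establishes the following formula. For trivial $K$, it is a numerical consequence of \cite{Ir23}; compare \cite{KKPY,CKK}.

\begin{prop}\label{prop:blowup}
Let $X$ be a connected $G$-variety, let $Z\subset X$ be a smooth $G$-irreducible subvariety of codimension $r\ge2$, and let $\widetilde X$ be the blow-up of $X$ along $Z$. Then, for every $m$,
$$n_m(\widetilde X)=n_m(X)+(r-1)\,n_m(Z).$$
\end{prop}

\noindent We realise $X$, $\widetilde X$ and $Z$ as the fixed loci of an action of $T=\mathbb G_m$ on a variety $W$. Localisation identifies their simple points with those of $W$, and the invertibility of the Seidel operator of $W$ gives the relation.

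\subsection{Comparing two theories}

Besides the ordinary genus zero Gromov--Witten theory, we use the $T$-equivariant theory, and theories twisted by an invertible multiplicative class of a $G$-equivariant vector bundle \cite{CG,Ts}. Each is considered both for $Y$ and for $[Y/K]$, and Definition~\ref{defi:simple} applies to it. The proof of Lemma~\ref{lemm:novikov} is also valid for twisted theories.

We recall Givental's formalism, with the sign of $z$ reversed; see \cite{Giv}, \cite{Ts} and \cite[Appendix~B]{CCIT09}. Let $\mathsf H$ be the state space, with dual bases $(\phi_\beta)$ and $(\phi^\beta)$. The base ring is complete and local, and its maximal ideal $\mathfrak m$ contains $q$. The \emph{cone} of the theory consists of the series
\begin{equation}\label{eq:cone}
z+u(z)+\sum_{n,d,\beta}\frac{q^{\omega\cdot d}}{n!}\Big\langle u(-\psi),\dots,u(-\psi),\frac{\phi_\beta}{z-\psi}\Big\rangle_{0,n+1,d}\phi^\beta,
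\end{equation}
where $u(z)$ is a power series with coefficients in $\mathsf H\otimes\mathfrak m$. Taking $u=\tau$ independent of $z$ gives the function $J(\tau)$. Its differential $M(\tau)\colon a\mapsto\partial_aJ(\tau)$ is the identity modulo $\mathfrak m$ and satisfies
\begin{equation}\label{eq:qde}
z\partial_aM(\tau)=M(\tau)\circ(a\star_\tau).
\end{equation}
Every point of the cone lies in $zM(\sigma)\mathsf H[[z]]$ for a unique $\sigma\in\mathsf H\otimes\mathfrak m$, and the tangent space at that point is $M(\sigma)\mathsf H[[z]]$.

\begin{lemm}\label{lemm:compare}
Consider a theory on $Y$ and a theory on $Y'$. Suppose that we have linear maps $\Phi$ between their spaces of Laurent series, one for the varieties and one for the stacks, such that:
\begin{enumerate}
\item $\Phi$ commutes with $z$, is independent of $\tau$, and reduces modulo $\mathfrak m$ to an isomorphism of state spaces;
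\item the map for the varieties is $G$-equivariant, and the map for the stacks agrees with it on the untwisted sector;
\item $\Phi J(\tau)$ lies on the cone of the second theory.
\end{enumerate}
Then there is an invertible formal change of variables $\tau\mapsto\sigma$ from $H(Y)^G$ to $H(Y')^G$ such that, both for the varieties and for the stacks,
\begin{equation}\label{eq:birkhoff}
\Phi M(\tau)=M'(\sigma)P,
\end{equation}
where $P$ is an invertible power series in $z$. The maps $P_0=P|_{z=0}$ identify the simple points of the two theories and preserve multiplicities.
\end{lemm}

\begin{proof}
First let $\tau$ range over the whole state space, and let $\sigma(\tau)$ be the parameter of the point $\Phi J(\tau)$. The derivatives of this family are tangent to the cone, which gives \eqref{eq:birkhoff} with $P$ a power series in $z$. Modulo $\mathfrak m$ we have $P=\Phi$, so $P$ is invertible. Apply $z\partial_a$ to \eqref{eq:birkhoff}, use \eqref{eq:qde}, cancel $M'(\sigma)$, and set $z=0$. We obtain
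\begin{equation}\label{eq:higgs}
P_0\circ(a\star_\tau)=(\partial_a\sigma\star'_\sigma)\circ P_0.
\end{equation}
By (3), $\Phi(1)\equiv1$ modulo $\mathfrak m$. Evaluating \eqref{eq:higgs} on the unit therefore shows that $d\sigma\equiv\Phi$ modulo $\mathfrak m$.

Now restrict $\tau$ to $H(Y)^G$. For the varieties, $\sigma(\tau)$ is then $G$-invariant, by uniqueness. At untwisted invariant parameters, the stack and the variety have the same function $J$, and their operators $M$ agree on the untwisted sector. By (2) and uniqueness, $\sigma(\tau)$ is the same for the stacks as for the varieties. Since the vectors $\partial\sigma/\partial t_i$ form a basis of the $G$-invariant part, the last assertion follows from \eqref{eq:higgs}.
\end{proof}

\subsection{The master space}

Let $W$ be the blow-up of $X\times\p^1$ along $Z\times\{0\}$. Let $T$ act on $\p^1$ with weight one at $0$. Then $G\times T$ acts on $W$, and $W^T$ is the disjoint union of three $G$-varieties $F$. We list their normal bundles $N_F$, with the weights as subscripts, and the sums $w_F$ of these weights. Here $E\subset\widetilde X$ is the exceptional divisor.
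$$
\begin{array}{c|c|c}
F & N_F & w_F\\ \hline
X & \mathcal O_{-1} & -1\\
\widetilde X & \mathcal O(-E)_{1} & 1\\
Z & (N_{Z/X})_{-1}\oplus\mathcal O_1 & 1-r
\end{array}
$$
Write $H_T^*(\mathrm{pt})=\dc[\lambda]$. Choose $\omega$ on $W$, and a basis $(\phi_i)$ of the free $\dc[\lambda]$-module $H_T(W)^G$. The equivariant quantum products at $\tau=\sum t_i\phi_i$ are defined over the first of the two normal domains
$$R=\dc[\lambda][[q,t]]\subset R'=\dc(\lambda)[[q,t]].$$
By the \emph{twisted theory} of $F$ we mean the theory twisted by the inverse equivariant Euler class of $N_F$.

\begin{lemm}\label{lemm:localise}
Let $\Phi$ be restriction to $W^T$, followed by Laurent expansion at $z=0$. Then Lemma~\ref{lemm:compare} applies, over $\dc(\lambda)$, to the equivariant theory of $W$ and the direct sum of the twisted theories of $X$, $\widetilde X$ and $Z$.
\end{lemm}

\begin{proof}
Only condition (3) needs an argument. For $W$ it is due to Givental, Brown \cite{Br} and Fan--Lee \cite{FL}. The same proof works for $[W/K]$, and we recall it. Compute $J(\tau)|_F$ by virtual localisation \cite{GP}, and let $x$ be the marking that carries $1/(z-\psi)$. Only fixed maps sending $x$ to $[F/K]$ contribute.

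Suppose that the component containing $x$ is not mapped into the fixed locus. Then it covers the closure of an orbit, so $\psi$ has non-zero weight and the contribution is a power series in $z$. Let $u(z)$ be the sum of $\tau|_F$ and all these contributions.

For any other fixed map, let $C_0$ be the maximal connected subcurve that contains $x$ and is mapped to $[F/K]$. The rest of the curve consists of branches attached to $C_0$ at nodes. Each branch, with its node as the distinguished marking, is a fixed map of the first kind. By the normalisation sequence, the virtual class of the fixed locus is obtained by gluing those of the branches to that of the space of maps $C_0\to[F/K]$. The moving part on $C_0$ is $R\Gamma(C_0,N_F)$, which produces the twisting. Each node contributes two factors. One is the Euler class of the invariant part of $N_F$, which also occurs in $u$ as a result of pushing forward to $W$ and restricting to $F$. The other is the smoothing factor $1/(-\psi-\psi')$, which is the factor $1/(z-\psi')$ of the branch at $z=-\psi$. The orders of the stacky nodes are absorbed by the Chen--Ruan pairing, as in the splitting axiom; see \cite{AGV} and \cite[Section~6]{CCIT15}.

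Thus the branches and the other markings on $C_0$ sum to insertions of $u(-\psi)$, and $J(\tau)|_F$ is the series \eqref{eq:cone} of the twisted theory.
\end{proof}

\begin{lemm}\label{lemm:untwist}
The twisted theory of $F$ has $n_m(F)$ simple points of multiplicity $m$.
\end{lemm}

\begin{proof}
A trivial summand of $N_F$ multiplies all genus zero invariants and the pairing by one constant. So we may replace $N_F$ by a bundle $N$ with a single weight $w=\pm1$. Its inverse Euler class is $(w\lambda)^{-\rk}\,\mathbf c$, where $\mathbf c$ is the multiplicative class defined by the series $(1+x/(w\lambda))^{-1}$. By Riemann--Roch, $R\Gamma(C,N)$ has rank
$$\rk N+c_1(N)\cdot d-\sum_j\mathrm{age}_j(N),$$
the sum being taken over the markings. After adjoining roots of $w\lambda$, the factor $(w\lambda)^{-\rk}$ is therefore removed by rescaling the pairing, the monomials $q^{\omega\cdot d}$, and the twisted sectors. By Lemma~\ref{lemm:novikov}, this does not affect simple points or multiplicities.

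It remains to treat the theory twisted by $\mathbf c$, over $\dc[[\lambda^{-1},q,\tau]]$. The quantum Riemann--Roch theorem of Coates--Givental \cite{CG} and Tseng \cite{Ts} states that its cone is the image of the ordinary cone under an operator $\Phi$. On each sector, $\Phi$ is multiplication by a series in $z^{\pm1}$ and characteristic classes of the eigenbundles of $N$. It is the identity modulo $\lambda^{-1}$, and on the untwisted sector Tseng's operator is that of Coates--Givental. Hence Lemma~\ref{lemm:compare} applies.
\end{proof}

\subsection{The determinant of the Seidel operator}

We use the shift operators $\mathbb S_+$ and $\mathbb S_-$ of the variety $W$ attached to the cocharacters $\pm1$ of $T$. By \cite[Definitions~3.9 and~3.13, Theorem~3.14, Corollaries~3.15 and~3.16]{Ir17}, they have the following properties.
\begin{enumerate}
\item They act on $H_T(W)[z][[q,t]]$, and are semilinear for $\lambda\mapsto\lambda\mp z$.
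\item They commute with $z\partial/\partial t_i+\phi_i\star$, and $\mathbb S_+\mathbb S_-$ is a power of $q$.
\item With $\Phi$ as in Lemma~\ref{lemm:localise}, we have
$$\Phi M(\tau)\,\mathbb S_+=\Big(\bigoplus_F q^{k_F}\Delta_F\,e^{-z\partial_\lambda}\Big)\Phi M(\tau).$$
Here $k_F$ is an integer, and $\Delta_F$ is a product over the Chern roots $\rho$ of $N_F$, in which a root of weight $1$ contributes $\rho+\lambda$ and a root of weight $-1$ contributes $(\rho-\lambda+z)^{-1}$.
\end{enumerate}
The exponent $k_Z$ is the same on all components of $Z$, because $\omega$ is $G$-invariant. Setting $z=0$, we obtain $R$-linear \emph{Seidel operators} $S_\pm$. They commute with all $\phi_i\star$, and their product is a power of $q$.

\begin{lemm}\label{lemm:seidel}
Let $P_0$ be given by Lemma~\ref{lemm:localise}. Then $P_0S_+P_0^{-1}=\bigoplus_F q^{k_F}U_F$, where $U_F$ is an endomorphism of $H(F)\otimes R'$ whose reduction modulo $(q,t)$ has the single eigenvalue $\pm\lambda^{w_F}$.
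\end{lemm}

\begin{proof}
By \eqref{eq:birkhoff} and property (3),
$$P\,\mathbb S_+P^{-1}=\bigoplus_F q^{k_F}\,M_F'(\sigma)^{-1}\,\Delta_F\,e^{-z\partial_\lambda}\,M_F'(\sigma).$$
The left side preserves power series in $z$. Hence so does the operator that follows $q^{k_F}$ on the right, and we let $U_F$ be its reduction modulo $z$. Since $M'_F(\sigma)$ is the identity modulo $(q,t)$, the reduction of $U_F$ is multiplication by $\Delta_F|_{z=0}$. This class is $\pm\lambda^{w_F}$ plus a nilpotent class.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
Let $e$ be the sum of the idempotents of all simple points of multiplicity $m$ in the equivariant theory of $W$. This set of points is Galois-invariant, so $e$ is defined over $\Frac R$. The subspace
$$\mathcal E=e\star\big(H_T(W)\otimes_{\dc[\lambda]}\Frac R\big)$$
is preserved by $S_\pm$. The eigenvalues of $S_\pm$ are integral over $R$, so the determinants $\delta_\pm=\det(S_\pm|_{\mathcal E})$ belong to $R$. Their product is a power of the prime element $q$. Therefore $\delta_+$ is a power of $q$ times a unit of $R$. The constant term of such a unit is invertible in $\dc[\lambda]$, so it lies in $\dc^\times$.

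We now compute $\delta_+$ over $R'$. By Lemmas~\ref{lemm:localise} and~\ref{lemm:untwist}, the map $P_0$ sends $\mathcal E\otimes\Frac R'$ onto a direct sum of $U_F$-invariant subspaces $\mathcal E_F\subset H(F)\otimes\Frac R'$ of dimensions $n_m(F)$. The characteristic polynomial of $U_F|_{\mathcal E_F}$ is a monic factor of that of $U_F$. It thus has coefficients in $R'$, and by Lemma~\ref{lemm:seidel} its reduction has the single root $\pm\lambda^{w_F}$. Hence $\delta_+$ is a power of $q$ times a unit of $R'$ with constant term
$$\pm\lambda^{\sum_F w_F\,n_m(F)}.$$
Comparing the two descriptions gives $\sum_Fw_F\,n_m(F)=0$, as required.
\end{proof}

\section{The invariant}

We now prove Theorem~\ref{theo:inv}. Throughout the section, $G$ is admissible and acts faithfully on a smooth projective irreducible threefold $X$. We call $G$ \emph{polyhedral} if it is isomorphic to $\aq$, $\sq$ or $\ac$. These are the only admissible groups that act faithfully on $\p^1$.

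\subsection{Invariant points and curves}

\begin{lemm}\label{lemm:local}
The following assertions hold.
\begin{enumerate}
\item If $p\in X^G$, then the representation $T_pX$ is irreducible.
\item Let $Z\subset X$ be a smooth irreducible $G$-invariant curve, and suppose that the kernel $G_Z$ of the action on $Z$ is non-trivial. Then $N=N_{Z/X}$ has no $G$-invariant line subbundle, and no non-trivial element of $G_Z$ acts on $N$ by a scalar. Moreover, $Z$ is a component of $X^{G_Z}$.
\item In the situation of \textup{(2)}, the group $G$ has a non-trivial cyclic normal subgroup. In particular, it is not polyhedral.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The representation $T_pX$ is faithful. Suppose that it is the sum of a line and a plane $U$. The kernel of $G\to\pgl(U)$ is then central, hence trivial, so $G$ is polyhedral. But every faithful representation of a polyhedral group has an irreducible summand of dimension at least three.

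(2) The group $G_Z$ acts faithfully on each fibre of $N$. If $N'\subset N$ is an invariant line subbundle, then $G_Z$ acts on $N'$ and $N/N'$ by two characters. They are constant along $Z$, hence invariant under conjugation by $G$. They also separate the elements of $G_Z$, so $G_Z$ is central, a contradiction. In the same way, an element acting on $N$ by a scalar is central. Finally, $N^{G_Z}$ is a proper $G$-invariant subbundle, so it is zero.

(3) If $G_Z$ acts faithfully on $\det N$, then it is cyclic. Otherwise, the kernel of this action is a non-trivial normal subgroup of $G$ that embeds in $\mathrm{SL}_2(\dc)$. The centre of this kernel is non-trivial, cyclic, and normal in $G$.
\end{proof}

\noindent In particular, $X^G$ and $s(X)$ are finite.

\subsection{Birational invariance}

If $G$ is not polyhedral, take $K$ trivial and put $\alpha=n_1$. If $G$ is polyhedral, take for $K$ the Klein four subgroup of a subgroup $\aq\subset G$, and put $\alpha=n_4-n_1$. Define
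$$\iota(X)=\alpha(X)+2|X^G|+2s(X).$$

\begin{lemm}\label{lemm:alpha}
For every linear representation $V$ of $G$, we have $\alpha(\p(V))=\dim V$. If $Z\subset X$ is a smooth irreducible $G$-invariant curve, then $\alpha(Z)=2$ if $Z$ is special, and $\alpha(Z)=0$ otherwise.
\end{lemm}

\begin{proof}
If $G$ is not polyhedral, every smooth invariant rational curve is special, and both claims follow from Lemma~\ref{lemm:basic}.

Let $G$ be polyhedral. The group $K$ preserves the eigenspaces in $V$ of each of its elements, so $\dim H_K(\p(V))=4\dim V$. By Lemma~\ref{lemm:basic}, there are $\dim V$ simple points, all of multiplicity $4$. By Lemma~\ref{lemm:local}(3), the action on $Z$ is faithful, and by Lemma~\ref{lemm:basic}(1) we may assume that $Z\cong\p^1$. Each involution in $K$ has two fixed points on $Z$, and $K$ exchanges them. Thus $\dim H_K(Z)=2+3$, so the two simple points have multiplicities $4$ and $1$.
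\end{proof}

\begin{prop}\label{prop:invariance}
The number $\iota(X)$ is a $G$-birational invariant.
\end{prop}

\begin{proof}
By equivariant weak factorisation \cite{AKMW}, it suffices to consider the blow-up $\widetilde X\to X$ of a smooth $G$-irreducible centre $Z$, with exceptional divisor $E$. By Lemma~\ref{lemm:local}(2), special curves are components of fixed loci of subgroups, and such components are smooth. Hence the strict transform gives a bijection between the special curves not contained in $Z$ and those not contained in $E$. We compute the change of $\alpha$ by Proposition~\ref{prop:blowup}.

Suppose that $Z$ is disconnected. Then $\alpha(Z)=0$, and neither $Z$ nor $E$ contains a fixed point or a special curve. No term of $\iota$ changes.

Suppose that $Z$ is a point $p$. Then $\alpha$ increases by $2$. Since $T_pX$ is irreducible, the plane $E$ contains no fixed point and no invariant line. The action on $E$ is faithful, because $G$ has trivial centre, so a special curve in $E$ would be a line. Thus $|X^G|$ decreases by one and $s$ is unchanged.

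Finally, suppose that $Z$ is an irreducible curve. By Lemma~\ref{lemm:local}(1), there are no fixed points on $Z$, hence none on $E$. Assume that $C\subset E$ is special, and let $g\ne1$ fix it pointwise. The curve $C$ dominates $Z$, so $g\in G_Z$. Since $g$ is not a scalar on $N_{Z/X}$, the curve $C$ is the section given by one of its eigenbundles. This line bundle is then $G$-invariant, contrary to Lemma~\ref{lemm:local}(2). So $s$ decreases by one if $Z$ is special, and is unchanged otherwise. By Lemma~\ref{lemm:alpha}, this compensates the change of $\alpha$.
\end{proof}

\subsection{Linear actions}

\begin{proof}[Proof of Theorem~\ref{theo:inv}]
Assertion (1) is Proposition~\ref{prop:invariance}.

Let $X=\p(V)$. Then $\alpha(X)=4$, and every special curve is a line. If $V$ is irreducible, there is no invariant point or line, so $\iota(X)=4$. If $V$ has a summand of dimension one, its complement is irreducible by Lemma~\ref{lemm:local}(1). There is then one fixed point and no invariant line, so $\iota(X)=6$. Otherwise, $V$ is the sum of two irreducible planes. Then $G$ is not polyhedral, so it acts faithfully on neither of the corresponding lines. In particular, the two summands are not isomorphic. There are thus exactly two special curves and no fixed points, so $\iota(X)=8$.

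If $X$ is rational, then $\dim H(X)^G=2+2\rk\pic^G(X)$. Since $\alpha(X)\le\sum_mn_m(X)$, assertion (3) follows from Lemma~\ref{lemm:basic}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:linear}]
By Schur's lemma, $G$ has trivial centre. It has an irreducible representation of dimension four, so it is admissible. Now $\iota(\p(V'))=\iota(\p(V))=4$.
\end{proof}

\begin{exam}
Let a polyhedral group $G\subset\pgl_2(\dc)$ act on the invariant quadric $Q\subset\p(\mathrm{Sym}^4\dc^2)$. Each involution in $K$ fixes a conic and two further points, which $K$ exchanges. Thus $\dim H_K(Q)=13$, the multiplicities are $4,4,4,1$, and $\alpha(Q)=2$. The group $\aq$ has two fixed points \cite[Section~2.3]{MP}, so $\iota(Q)=6$, in agreement with the projection from either of them. For $\sq$ and $\ac$ there are no fixed points and $\iota(Q)=2$, so these actions are not linearisable. The case of $\ac$ was treated in \cite{PZ} by the Noether--Fano method.
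\end{exam}

\begin{exam}
Let $S\subset(\p^1)^3$ be the sextic del Pezzo surface $x_1x_2x_3=1$, with $G=\sq$ acting by permutations and even changes of sign. This action is stably linearisable \cite{HT23}, has no fixed point, and has $\pic^G(S)\cong\dz$. With the trivial action on $\p^1$, Theorem~\ref{theo:inv}(3) gives $\iota(S\times\p^1)<6$. Every linear action of $\sq$ has $\iota=6$, so $S\times\p^1$ is still not linearisable.
\end{exam}

\section{Linearisation of Fano threefolds}

It remains to prove Theorems~\ref{theo:fixed}, \ref{theo:cube} and~\ref{theo:higher}. We use the fact that, for a linearisable action on a smooth projective variety, every abelian subgroup has a fixed point \cite[Proposition~5.3]{RY}.

\subsection{The fixed point theorem}

\begin{proof}[Proof of Theorem~\ref{theo:fixed}]
If $G$ is abelian, it has a fixed point. If $G$ is admissible and $|X^G|=s(X)=0$, then Theorem~\ref{theo:inv}(3) gives $\iota(X)<4$, so the action is not linearisable.

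We may thus assume that $G$ is non-abelian and has a central element $g\ne1$. Identify $\dc(X)$ with $\dc(\p(V))$. The eigenspaces of $g$ in $V$ are $G$-invariant, so $g$ lies in a subgroup $\mathbb G_m\subset\pgl(V)$ that commutes with $G$. Write $\dc(X)=k(y)$, where $k$ is the field of $\mathbb G_m$-invariants and $y$ has weight one. The field $k$ is rational, and every element of $G$ preserves $k$ and multiplies $y$ by an element of $k^\times$. Hence the $y$-adic valuation is $G$-invariant, and $g$ acts trivially on its residue field $k$. The centre of this valuation on $X$ is therefore irreducible, unirational, $G$-invariant, and contained in $X^g$. Let $F$ be the component of $X^g$ containing it; this component is smooth and $G$-invariant. If $\dim F\le1$, the centre is a fixed point or a special curve.

Suppose that $F$ is a surface. As a divisor over $\p(V)$, it is either exceptional or a plane fixed by $g$, so it is ruled. Let $H$ be the ample generator of $\pic^G(X)$. Since $F$ is a positive multiple of $H$ and $K_F$ is not nef, adjunction shows that $X$ has index at least two. Smooth del Pezzo threefolds of degree at most three are irrational \cite{ClG,Vo,Gr}. By the classification \cite{IP}, the threefold $X$ is an intersection of two quadrics, a divisor of bidegree $(1,1)$ in $\p^2\times\p^2$, or $(\p^1)^3$.

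In the first case, linearisability implies that $X$ contains a $G$-invariant line \cite[Theorem~24]{HT22}. This line is special, because a non-abelian finite subgroup of $\pgl_2(\dc)$ with non-trivial centre is dihedral. In the other two cases, $g$ acts trivially on $\pic(X)$, which embeds in $\pic(F)$ by the Lefschetz theorem. So $g$ acts on each factor of the ambient product. The ample divisor $F$ surjects onto every factor, hence $g=1$, a contradiction.
\end{proof}

\subsection{The product of three lines}

\begin{proof}[Proof of Theorem~\ref{theo:cube}]
If $G$ fixes a point, we may take it to be $(\infty,\infty,\infty)$. Then $G$ acts on $\mathbb A^3\subset X$ by affine transformations. It fixes the barycentre of an orbit, so this action is linear. Next, the map $h\mapsto(h(0),h(1),h(\infty))$ identifies $\pgl_2(\dc)$ with an open subset of $X$, on which $\pgl_2(\dc)\times\st$ acts by left and right multiplication. The groups $\st$ and $D_n$, for $n$ odd, lift to $\mathrm{GL}_2(\dc)$. Hence their product acts linearly on the space of $2\times2$ matrices. This proves that (2) implies (1).

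Conversely, suppose that the action is linearisable and has no fixed point. The group $G$ permutes the factors transitively. An element of finite order that permutes them cyclically can be written, in suitable coordinates, as
$$\rho(x_1,x_2,x_3)=(\zeta x_2,\zeta x_3,\zeta x_1)$$
with $\zeta$ a root of unity. If $\rho$ has order three, we can take $\zeta=1$, and then $X^\rho$ is the diagonal. We claim that $G$ preserves an irreducible curve of tridegree $(1,1,1)$.

If $G$ is not dihedral, Theorem~\ref{theo:fixed} gives a special curve $Z$. It dominates each factor, so $G_Z$ maps injectively to $\st$. The image is a non-trivial normal subgroup of a transitive group. Hence $G_Z$ contains an element $\rho$ of order three as above, and $Z=X^\rho$.

If $G$ is dihedral, its rotation subgroup is generated by an element $\rho$ as above. If $\zeta^3=1$, we take the curve $X^\rho$. Otherwise, $\rho$ fixes only $(0,0,0)$ and $(\infty,\infty,\infty)$, so every $\rho$-invariant smooth rational curve contains both points. It follows that there are exactly three $\rho$-invariant irreducible curves of tridegree $(1,1,1)$, namely $x\mapsto(x,ax,a^2x)$ with $a^3=1$. The group $G/\langle\rho\rangle$ has order two, so it preserves one of them. This proves the claim.

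After conjugation, $G$ preserves the diagonal, so $G\subset\pgl_2(\dc)\times\st$. Let $\overline G$ be its projection to $\pgl_2(\dc)$. It is not cyclic, since $G$ has no fixed point. Suppose that $\overline G$ contains $\dz_2^2$. A Sylow $2$-subgroup of the preimage of $\dz_2^2$ in $G$ is abelian. It preserves one factor of $X$ and acts on it without fixed points, which contradicts linearisability. Therefore $\overline G\cong D_n$ with $n$ odd.
\end{proof}

\subsection{The family \textnumero 3.13}

A member $X$ of this family is given in $\p^2\times\p^2\times\p^2$ by three equations $B_i(x_i,x_{i+1})=0$, where $i\in\dz_3$ and the bilinear forms $B_i$ are non-degenerate. The projection to any two factors is the blow-up of a smooth divisor of bidegree $(1,1)$ along a curve that embeds as a conic in both factors. The three hyperplane classes generate the nef cone, so $\aut(X)$ acts on the ambient product; see \cite[Lemmas~2.4 and~2.5]{KP}. The map in the next proof comes from the toric link of \cite[Section~3]{KP}.

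\begin{prop}\label{prop:313}
Let $X$ be a $G$-Fano threefold in the family \textnumero 3.13. Suppose that $G$ fixes a point and has no non-trivial cyclic normal subgroup. Then the action is linearisable if and only if $G$ permutes the three factors through $\dz_3$.
\end{prop}

\begin{proof}
Let $(p_1,p_2,p_3)$ be the fixed point, and let $G_0$ be the kernel of $G\to\st$. By the assumption on $G$, the group $G_0$ is neither trivial nor cyclic. Let $Y_i\cong\p^1$ be the pencil of lines through $p_i$. It contains the two lines
$$\ell_i^+=\{B_i(\,\cdot\,,p_{i+1})=0\},\qquad \ell_i^-=\{B_{i-1}(p_{i-1},\,\cdot\,)=0\}.$$
If they coincide, then $(p_{i+1},p_{i-1})$ lies on the curve blown up by the corresponding projection. The group $G_0$ acts faithfully on this rational curve with a fixed point, so it is cyclic. Hence $\ell_i^+\ne\ell_i^-$ for all $i$.

The projections from the points $p_i$ define a $G$-equivariant map
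$$X\dashrightarrow Y=Y_1\times Y_2\times Y_3.$$
To find its fibre over a triple of lines $\langle p_i,v_i\rangle$, put $x_i=u_ip_i+v_i$. The equations of $X$ become
$$B_i(p_i,v_{i+1})\,u_i+B_i(v_i,p_{i+1})\,u_{i+1}+B_i(v_i,v_{i+1})=0,\qquad i\in\dz_3.$$
This linear system has determinant $\prod_iB_i(p_i,v_{i+1})+\prod_iB_i(v_i,p_{i+1})$. At $(\ell_1^+,\ell_2^+,\ell_3^+)$ the second product vanishes and the first does not. So the map is birational.

Every non-trivial subgroup of $D_n\times\st$ is supersolvable, and so has a non-trivial cyclic normal subgroup. By Theorem~\ref{theo:cube}, the action is therefore linearisable exactly when $Y^G\ne\emptyset$. If $G$ permutes the factors through $\dz_3$, it fixes $(\ell_1^+,\ell_2^+,\ell_3^+)$. Suppose that $G$ surjects onto $\st$. The group $G_0$ acts non-trivially on each $Y_i$, so its only fixed points on $Y_1$ are $\ell_1^\pm$. An element exchanging the last two factors exchanges these two points. Hence $Y^G=\emptyset$.
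\end{proof}

\begin{exam}\label{exam:frames}
Let $X$ be the variety of triples of points of $\p^2$ that are pairwise orthogonal for the standard quadratic form. Let the rotation group $\sq$ of the cube act on $\p^2$ and, at the same time, permute the three points as it permutes the coordinate axes. This action fixes the triple of coordinate points. Its generic twist is rational by \cite[Theorem~1.2(ii)]{KP}, so it is stably linearisable. By Proposition~\ref{prop:313}, it is not linearisable.
\end{exam}

\subsection{The remaining families}

\begin{proof}[Proof of Theorem~\ref{theo:higher}]
Assume (2). In the family \textnumero 2.21, every finite group with a fixed point is linearisable \cite[Proposition~4.2]{MP}. The family \textnumero 3.27 consists of $(\p^1)^3$ and is covered by Theorem~\ref{theo:cube}. The family \textnumero 3.13 is covered by Proposition~\ref{prop:313}.

Assume (1). The group $G$ is admissible, and by Lemma~\ref{lemm:local}(3) there are no special curves. So Theorem~\ref{theo:fixed} gives a fixed point $p$. Since $X$ is rational, it lies in one of the six families listed in the introduction \cite[Theorem~1.1]{KP}. In view of Proposition~\ref{prop:313}, we only have to exclude three of them.

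Let $X$ be in the family \textnumero 2.12, and twist it by a Galois extension of fields with group $G$. The resulting form has Picard rank one, and it is rational by Hilbert's Theorem~90. But no such form is rational \cite[Theorem~1.2(iii)]{KP}.

Let $X$ be in the family \textnumero 2.32, that is, a divisor of bidegree $(1,1)$ in $\p^2\times\p^2$. The tangent lines to the fibres of the two projections span an invariant plane in $T_pX$. This contradicts Lemma~\ref{lemm:local}(1).

Finally, let $X$ be in the family \textnumero 4.1, that is, a divisor of multidegree $(1,1,1,1)$ in $(\p^1)^4$. The group $G$ permutes transitively the four coordinate lines of $T_p(\p^1)^4$, so the invariant hyperplane $T_pX$ contains none of them. An element preserving each factor therefore acts on $T_p(\p^1)^4$ by a scalar, so it is central, hence trivial. Thus $G$ is a transitive subgroup of $\sq$, and it contains an involution inducing a double transposition. In suitable coordinates, this involution is $(x_1,x_2,x_3,x_4)\mapsto(x_2,x_1,x_4,x_3)$. Its action on a smooth invariant divisor of multidegree $(1,1,1,1)$ is not linearisable \cite[Theorem~A]{CKK}.
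\end{proof}

\end{document}
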